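\documentclass[11pt,twoside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\g}{\mathfrak g}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fu}{\mathfrak u}
\newcommand{\bU}{\overline U}
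\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[A signature which detects the Hitchin component]{A Signature which Detects the Hitchin Component}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a closed oriented surface of genus $g\geq2$, and let $n\geq3$. Characteristic classes do not distinguish the Hitchin representations of $\pi_1X$ in $\GL(n,\R)$ from representations with compact image. We attach to every irreducible representation a non-degenerate Hermitian form of rank $2^{(g-1)n^2+1}$, using the quantum character variety of $X$ at $\sqrt{-1}$ and the reflection of $X\times[0,1]$. We prove that this form is definite on exactly one component of the character variety, which is a Hitchin component, and has signature zero on all the others.

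This is a higher rank counterpart of Goldman's characterization of Fuchsian representations. Together with the characteristic classes, the signature is a complete invariant of the components for $\PGL(n,\R)$.
\end{abstract}

\maketitle

\section{Introduction}

Fix a closed oriented surface $X$ of genus $g\geq2$. For a reductive Lie group $G$, write
$$\cR_G=\Hom^{\mathrm{red}}(\pi_1X,G)/G$$
for the space of conjugacy classes of reductive representations. The first way to separate the components of $\cR_G$ is by the topological type of the flat bundle. For $\SL(2,\R)$ this is enough to recognize the geometrically significant representations: by Goldman \cite{Go}, $\rho$ is Fuchsian if and only if its Euler number is $\pm(g-1)$. If $\rho$ is irreducible, the cup product is a symmetric form of rank $4g-4$ on $H^1(X,\R^2_\rho)$, whose signature is $\pm4$ times the Euler number \cite{Me}. So Goldman's theorem says that \emph{$\rho$ is Fuchsian if and only if a certain natural form is definite}.

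For $n\geq3$ the Fuchsian representations are replaced by the Hitchin representations \cite{Hi}, and characteristic classes no longer detect them. Oliveira \cite{Ol} classified real projective bundles of even rank $n\geq4$ by two invariants $(\mu_1,\mu_2)$, which take $2^{2g+1}+1$ values, and proved that $\cR_{\PGL(n,\R)}$ has $2^{2g+1}+2$ components. The Hitchin component shares its invariants with a component containing representations with compact image. The same happens for odd $n$ \cite{Hi} and for $\GL(n,\R)$ \cite{BGG}. Hitchin representations have since been characterized by equivariant curves of flags \cite{La,Gu,FG} and by coordinates attached to a lamination \cite{BD}. To our knowledge, no counterpart of the form above has been found.

In this paper we construct one. Let $\cA(X)$ be the algebra of functions on the quantum $\GL(n)$-character variety of $X$ \cite{BBJ2}, at the value $i=\sqrt{-1}$ of the parameter. Framed oriented links in $X\times[0,1]$ define elements of $\cA(X)$, which multiply by stacking and satisfy $L_+-L_-=2iL_0$. The functions on the classical character variety map to the centre of $\cA(X)$, so each representation $\rho$ has a fibre $\cA_\rho$. Throughout, irreducible means irreducible over $\C$, and
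$$d=(g-1)n^2+1$$
is half the dimension of $\cR_{\GL(n,\R)}$. Our main result is the following (see Propositions \ref{fibre} and \ref{cut} and Theorem \ref{main}).

\begin{theorem}\label{main1}
Let $n\geq3$, and let $\rho:\pi_1X\to\GL(n,\R)$ be irreducible. Then $\cA_\rho$ is the algebra of endomorphisms of a vector space $W_\rho$ of dimension $2^d$. The reflection of $[0,1]$ acts on it as the adjoint for a non-degenerate Hermitian form on $W_\rho$.

The absolute value $\sigma(\rho)$ of the signature of this form extends to a locally constant function on $\cR_{\GL(n,\R)}$. It equals $2^d$ on exactly one component, which is a Hitchin component, and vanishes on every other component.
\end{theorem}

The construction is algebraic in $\rho$ and natural under diffeomorphisms of $X$ (Remark \ref{natural}). It involves no complex structure, flags or lamination. The theorem says that being Hitchin is a unitarity condition, and it supplies the invariant missing from the count in \cite{Ol}:

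\begin{theorem}\label{main2}
Let $n\geq3$. An irreducible $\rho:\pi_1X\to\GL(n,\R)$ is Hitchin if and only if $\cA_{\chi\rho}$ has a non-zero $*$-representation on a Hilbert space for some character $\chi:\pi_1X\to\{\pm1\}$. This character is then unique.
\end{theorem}

\begin{theorem}\label{main3}
For a representation in $\PGL(n,\R)$, $n\geq3$, let $\sigma$ be the sum of the values of $\sigma$ on its lifts to $\GL(n,\R)$ with determinant $\pm1$. Then $\sigma\leq2^d$, with equality exactly on the Hitchin component. Two points of $\cR_{\PGL(n,\R)}$ lie in the same component if and only if they have the same topological type and the same $\sigma$.
\end{theorem}

The source of positivity is visible in one formula. For a quantum $2\times2$ matrix with the relations \eqref{relations} below,
$$\Bigl(\frac{\alpha\delta+\delta\alpha}2\Bigr)^2=\alpha^2\delta^2-\beta^2\gamma^2 .$$
If the entries are self-adjoint operators, their squares form a totally non-negative matrix. For a surface with boundary we find unitary fibres by a degeneration. For a closed surface we must also reduce by a small quantum group, which is not semisimple and so destroys evident positivity. We cut $X$ along a separating curve, reglue with all possible signs, and prove a Parseval identity for the resulting signatures. The classification of components in \cite{BGG} then shows that only one term of this identity can be non-zero.

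Several tools come from earlier work. The appearance of the classical character variety in the centre of a skein algebra is due to Bonahon and Wong \cite{BW}. At odd roots of unity, Ganev, Jordan and Safronov \cite{GaJS} proved that the fibres over good points are matrix algebras; see also \cite{BFR2,Div}. We follow them in using the Poisson orders of \cite{BG}, but give proofs since our root of unity is even. Filtrations of skein algebras of the kind we use are studied in \cite{BFR}. Signatures of Hermitian forms in quantum topology appear in \cite{DE,GLPS}, and a different link between total positivity and quantum matrices, at generic parameter, is surveyed in \cite{LL}. What is new here is the determination of the signature.

\section{Representations of $\pi_1X$ in $\GL(n,\R)$}

\subsection{Hitchin and non-Hitchin components}

From now on $n\geq3$, $G=\GL(n,\C)$ and $\eta=(-1)^{n-1}$. Let $T\subset G$ be the diagonal torus, $T_1=T\cap\SL(n,\C)$ and $T_2=\{t\in T\mid t^2=1\}$. For $\rho=(A_1,B_1,\dots,A_h,B_h)\in G^{2h}$ put
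$$c(\rho)=\prod_{j=1}^h[A_j,B_j]\in\SL(n,\C).$$
Standard generators $a_j,b_j$ identify $\Hom(\pi_1X,G)$ with $c^{-1}(1)\subset G^{2g}$. This is an irreducible normal complete intersection \cite[\S11]{Si2}. Its smooth points are those where $c$ is a submersion, that is, those with scalar centralizer.

A real representation is \emph{Hitchin} if its projectivization deforms to a Fuchsian representation composed with the irreducible representation of dimension $n$. Such representations form one component of $\cR_{\PGL(n,\R)}$, and $2^{2g}$ components of $\cR_{\GL(n,\R)}$, which the characters $\pi_1X\to\{\pm1\}$ permute simply transitively. Besides these, $\cR_{\GL(n,\R)}$ has exactly one component for each value of the Stiefel--Whitney classes $(w_1,w_2)$ \cite[Theorem 5.2]{BGG}.

By Labourie \cite{La}, a Hitchin representation is irreducible and its non-trivial elements have real eigenvalues of the same sign and distinct moduli. Their attracting flags lie on an equivariant curve $\xi$ of flags, defined on $\partial\pi_1X$, such that $\xi^j(x)+\xi^k(y)+\xi^l(z)$ is direct when $x,y,z$ are distinct and $j+k+l\leq n$.

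\begin{definition}
Let $\cH^+\subset\cR_{\GL(n,\R)}$ be the Hitchin component on which all $\eta A_j$ and $\eta B_j$ have positive eigenvalues.
\end{definition}

\begin{lemma}\label{diagonal}
Each non-Hitchin component contains a representation for which $A_1$ has a simple positive and a simple negative eigenvalue.
\end{lemma}
\begin{proof}
Take the sum of the sign characters given by classes $x$, $y$, $w_1+x+y$ in $H^1(X,\Z_2)$ and of $n-3$ trivial characters. Its classes are $w_1$ and $w_2=(x+w_1)(y+w_1)$. Put $x(a_1)=1$ and $y(a_1)=0$, and use the values on $a_2,b_2$ to obtain either value of $w_2$. Multiply the summands by positive characters to make the eigenvalues of $A_1$ distinct. The result is reducible, hence not Hitchin.
\end{proof}

Write $g=h'+h''$ with $h',h''\geq1$, and $\rho=(\rho',\rho'')\in G^{2h'}\times G^{2h''}$. If $c(\rho'')$ is diagonal, we obtain new representations
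\begin{equation}\label{twist}
\rho_t=(\rho',t\rho''t^{-1}),\qquad t\in T_2/\pm1.
\end{equation}

\begin{lemma}\label{onetwist}
If $\rho$ is real, at most one of the $\rho_t$ is Hitchin.
\end{lemma}
\begin{proof}
For a Hitchin representation, use an eigenbasis of $c(\rho'')$ ordered by moduli. By the property of $\xi$ recalled above, the attracting eigenvectors $x$ of $A_1$ and $y$ of $A_g$ have no zero coordinate. The signs of the $y_j/x_j$ define an element of $T_2/\pm1$. It depends continuously on the class in $\cR_{\PGL(n,\R)}$, so it is constant on the Hitchin component. Passing from $\rho$ to $\rho_t$ multiplies it by $t$.
\end{proof}

\subsection{Smooth points near a reductive representation}

Our invariant will first be defined at smooth points. The next result shows that singular points cannot separate its values.

\begin{proposition}\label{local}
Every reductive $\rho_0\in\Hom(\pi_1X,\GL(n,\R))$ has arbitrarily small neighbourhoods whose smooth points form a non-empty connected set.
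\end{proposition}
\begin{proof}
Let $\g=\mathfrak{gl}(n,\R)$, let $L$ be the centralizer of $\rho_0$, with Lie algebra $\fl$, and consider the symplectic $L$-module $H=H^1(X,\g_{\rho_0})$. Let $Q\subset H$ be the zero set of the cup square, which is the moment map of $L$. Over $\C$, the germ at $\rho_0$ is isomorphic to its tangent cone, the product of $Q$ with a vector space \cite{GM}, \cite[\S2]{Si1}. The same holds over $\R$. Indeed, the formal isomorphisms inducing the identity on the tangent cone form a torsor under a pro-unipotent real group, which has a real point, and Artin approximation applies. By normality, $Q_\C$ is irreducible.

We claim that $H$ has an $L$-invariant Lagrangian subspace. The multiplicity space in $H$ of a simple $L$-module is $H^1(X,M)$, where $M$ is its multiplicity space in $\g$. Modules which are not self-dual occur in dual pairs, and we select one isotypic component from each pair. In the self-dual case, $H^1(X,M)$ has a non-degenerate $\pm$-symmetric or $\pm$-Hermitian form over $\R$, $\C$ or $\mathbb H$. Its rank $(2g-2)\dim M+2\dim H^0(X,M)$ is even, so it is hyperbolic unless it has a non-zero signature. By \cite{Me}, this signature is a characteristic number of $\rho_0$, viewed in the centralizer of $L$. That group is a product of general linear groups over $\R$, $\C$ and $\mathbb H$. Its only real characteristic classes of degree two are first Chern classes, which vanish on flat bundles. This proves the claim.

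Thus $H=E\oplus E^*$ and $Q=\{(x,y)\mid y\perp\fl x\}$. Let $E^\circ$ be the set of $x$ whose stabilizer in $\fl$ consists of scalars. Over $\C$, any other $x$ is killed by a non-scalar $\zeta\in\fl_\C$ which is nilpotent or the derivative of a cocharacter. There are countably many conjugacy classes of such $\zeta$. The Euler characteristic gives $H\cong\g^{2g-2}\oplus\fl^2$ as $L$-modules. So the kernel of $\zeta$ in $E_\C$ has codimension $(g-1)\rk\ad_\g\zeta+\rk\ad_\fl\zeta$, and the union of its $L_\C$-translates has codimension at least $(g-1)\rk\ad_\g\zeta\geq2$.

Hence $E^\circ$ meets each ball in a non-empty connected set. Over $E^\circ$, the cone $Q$ is a vector bundle consisting of smooth points. Since $Q_\C$ is irreducible, this bundle is dense in the smooth locus of $Q$. Products of balls give the required neighbourhoods.
\end{proof}

\section{The quantum general linear group at $\sqrt{-1}$}

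Let $V$ have basis $e_1,\dots,e_n$, let $v$ be a variable, and put $q=v^{-2}$. Define $\check R$ on $V\otimes V$ by
$$\check R(e_j\otimes e_k)=\begin{cases}e_k\otimes e_j&\text{if }j\leq k,\\ q\,e_k\otimes e_j+(1-q)e_j\otimes e_k&\text{if }j>k.\end{cases}$$
The bialgebra $\cO_v^+$ of Dipper and Donkin \cite{DD} is generated by the matrix coefficients $x_{jk}$ of $V$, with the relations which make $\check R$ a comodule map. The ordered monomials form a basis. Inverting the quantum determinant gives a Hopf algebra $\cO_v$, which is a cocycle twist of the usual quantum $\GL(n)$. Its finite-dimensional comodules form the usual ribbon category, with braiding $v\check R$ and twist $v^n$ on $V$.

We set $v=i$, so that $q=-1$, and drop the subscript. Entries in one row commute, entries in one column anticommute, and each submatrix $\left(\begin{smallmatrix}\alpha&\beta\\\gamma&\delta\end{smallmatrix}\right)$ satisfies
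\begin{equation}\label{relations}
\beta\gamma=-\gamma\beta,\qquad\delta\alpha=\alpha\delta+2\gamma\beta.
\end{equation}
We use the following facts; see \cite{DD} for the structure of $\cO$.

\begin{enumerate}
\item[(Q1)] The elements $z_{jk}=x_{jk}^2$ and $\det(z)^{-1}$ generate a central Hopf subalgebra $Z_0\cong\C[G]$, over which $\cO$ is free of rank $2^{n^2}$. The square of a principal quantum minor is the same minor of $z$. Each $G$-module $E$ thus gives a \emph{Frobenius comodule} $E^{\mathrm{Fr}}$. From the formula for $\check R$, both braidings of $V^{\mathrm{Fr}}$ with a comodule of degree $k$ are $(-1)^k$ times the flip. The twist and the pivotal element act on $V^{\mathrm{Fr}}$ by $\eta$.
\item[(Q2)] Comodules are graded by the weights of $T$, and their formal characters determine their classes in the Grothendieck ring. The braiding is the flip composed with an operator which is invertible and diagonal, up to terms raising the weight of the first factor and lowering that of the second.
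\item[(Q3)] Let $\fu$ be the Hopf algebra dual to the fibre of $\cO$ at $1\in G$. It is graded by weights. It has a triangular decomposition $\fu=\fu^-\otimes\C[T_2]\otimes\fu^+$, where $\fu^\pm$ is generated by skew-primitive elements whose weights are $\pm$ the simple roots.
\end{enumerate}
In (Q3), no further generators are needed at this small root of unity. Indeed, the algebras $\fu^\pm$ so generated surject onto the Nichols algebra of type $A_{n-1}$ at $-1$, which has dimension $2^{n(n-1)/2}$ \cite{AD}.

\begin{lemma}\label{unimodular}
A left integral $\Lambda$ of $\fu$ is also a right integral.
\end{lemma}
\begin{proof}
The monomial basis shows that the weights of $\fu$ are symmetric about $0$. The Frobenius pairing shows that they are symmetric about half the weight of $\Lambda$. So $\Lambda$ has weight zero and commutes with $T_2$. Right multiplication preserves $\C\Lambda$, so the generators of non-zero weight kill it.
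\end{proof}

The operator $R=\mathrm{flip}\circ\check R$ is real and satisfies $R^2=1$. This gives two antilinear involutions of $\cO$, both compatible with the coproduct:
\begin{equation}\label{symmetries}
x_{jk}^*=x_{jk},\qquad\kappa(x_{jk})=x_{n+1-j,n+1-k}.
\end{equation}
The first reverses products, as one also sees from \eqref{relations}. The second preserves products, because reversing the basis of $V$ turns $\check R$ into $\check R_{21}=\check R^{-1}$. Since $\bar\imath=i^{-1}$, the induced antilinear functors on comodules invert the braiding and the twist. The functor induced by $*$ also reverses tensor products, and it preserves formal characters.

\section{Skein algebras of surfaces with boundary}

\subsection{Definitions and standard properties}

Let $Y$ be either an annulus or a surface of genus $h\geq1$ with one boundary component. View it as a disc with $1$ or $2h$ bands, and mark a point $p$ on the outer boundary. The \emph{stated skein algebra} $\cL(Y)$ is spanned by ribbon graphs in $Y\times[0,1]$, labelled by comodules, whose free ends lie on $\{p\}\times[0,1]$ and carry vectors. The relations are the local Reshetikhin--Turaev relations and the absorption of coupons into the vectors. The product is stacking. It is an $\cO$-comodule algebra of degree zero, hence a $\fu$-module algebra. We write $U$ for the algebra of the annulus and $\cL_h$ for that of genus $h$.

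The following properties hold for the comodules of any coribbon Hopf algebra, and do not require semisimplicity. See \cite[\S2]{GuJS} and \cite{BBJ1} for (S1), \cite{Ma} for the algebra $U$, and \cite{BFR,Fa} for the maps $m$ and $\Phi$.

\begin{enumerate}
\item[(S1)] A skein is in \emph{normal form} if it has one strand in each band and the heights of its ends follow the order of the feet of the bands. This identifies $\cL(Y)$, as a vector space, with a tensor product of copies of $\cO$, one for each band. The algebra $\cL_{h'+h''}$ is the braided tensor product of $\cL_{h'}$ and $\cL_{h''}$.
\item[(S2)] With the coproduct and the counit $\varepsilon$ of $\cO$, the algebra $U$ is a braided Hopf algebra with bijective antipode $S$. Each band gives a homomorphism $U\to\cL(Y)$. So does the outer boundary; this is the \emph{moment map} $m$. In $\cL_{h'+h''}$ one has $m(x)=\sum m'(x_{(1)})m''(x_{(2)})$.
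\item[(S3)] The core of the annulus labelled by $E$ is the quantum character $\chi_E\in U$. It is invariant, and $E\mapsto\chi_E$ is a homomorphism on the Grothendieck ring.
\item[(S4)] Encircling a strand defines an equivariant homomorphism $\Phi:U\to\cO^*$. Moving a boundary loop past the ends of a skein defines a homomorphism $\Theta:U\to\cO^*\otimes U$, written $x\mapsto\sum x_{[-1]}\otimes x_{[0]}$. It satisfies $(\varepsilon\otimes\id)\Theta=\id$, $(\id\otimes\Phi)\Theta=\Delta\Phi$ and
\begin{equation}\label{moment}
m(x)\,a=\sum(x_{[-1]}\cdot a)\,m(x_{[0]}),\qquad a\in\cL(Y).
\end{equation}
\end{enumerate}

By (Q1), a Frobenius strand passes freely through any other strand. So $\cO^*$ may be replaced by $\fu$ in (S4), and $\Phi(z)=\varepsilon(z)$ and $\Theta(z)=1\otimes z$ for $z\in Z_0$. Also, the braiding of comodules of degree zero depends only on the action of $\fu$.

Let $K_1,\dots,K_n\in U$ be the principal quantum minors, and let $t_k\in T_2$ have $-1$ in the $k$ corresponding places. (Whether the minors are leading or trailing depends on conventions and will not matter.) They are matrix coefficients of extremal vectors, so
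\begin{equation}\label{minors}
\Phi(K_k)=t_k,\qquad\Theta(K_k)=t_k\otimes K_k,\qquad K_k^2=\text{the same minor of }z.
\end{equation}
For the last equality, note that the squares of $K_k$ in $U$ and in $\cO_v$ have the same image under $\Phi$, which is injective for generic $v$ \cite{JL}.

\subsection{The central subalgebra and the reflections}

Let $Z\subset\cL(Y)$ be the span of the normal forms with Frobenius labels. By (Q1) it is $\C[G]$ or $\C[G^{2h}]$ as an algebra, and $\fu$ fixes it. It is central, because the signs in (Q1) cancel at the two ends of a strand.

A Frobenius strand depends only on its homotopy class and on the parity of its framing. Hence $m|_{Z_0}$ is the pull-back by $\pm c:G^{2h}\to G$. The sign is $+$. Indeed, the standard unknotted embedding of $Y\times[0,1]$ in a ball evaluates each band, and also the boundary, by $\varepsilon$.

\begin{notation}
We write $U_c$ and $\cL_\rho$ for the fibres over $c\in G$ and $\rho\in G^{2h}$. They are $\fu$-module algebras.
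\end{notation}

Reflect $[0,1]$ and apply the functor induced by $*$ to the labels. The properties of \eqref{symmetries} show that this preserves the skein relations. We obtain an antilinear anti-involution $*$ of $\cL(Y)$, compatible with the coaction and with the maps in (S1) and (S2). In particular it preserves weights. By (Q1) it multiplies the matrix $(z_{jk})$ of a band by a scalar, and this scalar is $1$ because $\varepsilon(x^*)=\overline{\varepsilon(x)}$. So $*$ acts on the fibres over real points.

Similarly, a reflection of $Y$ fixing $p$, together with $\kappa$, gives an antilinear automorphism of $\cL_h$ commuting with $*$. It reverses the boundary, so we have:

\begin{lemma}\label{reverse}
There is a real algebraic automorphism $\rho\mapsto\rho^\kappa$ of $\GL(n,\R)^{2h}$ such that $c(\rho^\kappa)$ is conjugate to $c(\rho)^{-1}$, and such that $\cL_{\rho^\kappa}$ is a $C^*$-algebra whenever $\cL_\rho$ is.
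\end{lemma}

Let $\Lambda^kV$ be the quantum exterior powers, and put $P(s)=\sum_k\chi_{\Lambda^kV}s^k\in U[s]$. Its coefficients are self-adjoint. Comparing formal characters and using (Q1), we get
\begin{equation}\label{square}
P(s)P(-s)=\det(1-s^2\eta z).
\end{equation}

\subsection{A degeneration}

\begin{proposition}\label{degeneration}
The algebra $\cL(Y)$ is a domain of finite global dimension. It is free over $Z$ of rank $2^{bn^2}$, where $b$ is the number of bands. Its fibres over a non-empty open subset of $\GL(n,\R)^b$ are $C^*$-algebras.
\end{proposition}
\begin{proof}
The normal forms with polynomial labels span a subalgebra $\cL^+=(\cO^+)^{\otimes b}$, and $\cL(Y)$ is its localization at the central elements $\det(z)$.

Number the feet $1,\dots,2b$. To restore normal form after a product or after $*$, we exchange heights of ends. All exchanges between different feet $j<l$ are crossings of the same type. By (Q2), their off-diagonal terms move the weight $\nu_j$ at $j$ in one fixed direction and $\nu_l$ in the opposite one. So these terms strictly lower one of the two degrees $\pm\sum_jj\,\mathrm{ht}(\nu_j)$, where $\mathrm{ht}$ is linear and positive on positive roots. Filter by that degree.

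In the associated graded algebra, these crossings contribute only a bicharacter. There remains one crossing in each band, because $(E\otimes F)^*=F^*\otimes E^*$. It twists the product of $\cO^+$ by the $R$-matrix on one side, which replaces $\check R$ by $\check R_{21}$ on that side of the relations. As $\check R_{21}$ is obtained from $\check R$ by reversing the basis, this twisted algebra is again $\cO^+$, with one index reversed. The element $z_{jk}$ is still a non-zero multiple of the square of $x_{jk}$, since $R$ acts diagonally on $e_j\otimes e_j$.

Now refine the filtration by giving the entry in position $(j,k)$ of this quantum matrix the weight $jk$. Then $\gamma\beta$ has lower weight than $\alpha\delta$ in \eqref{relations}. Combining the two weights, and adding a large multiple of the polynomial degree, we obtain positive weights $w(x)$ for the $bn^2$ generators such that, modulo lower terms:
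\begin{itemize}
\item any two generators commute up to a non-zero scalar;
\item $x^*$ is a non-zero multiple of $x$;
\item $x^*x=k_xz_x$, where $z_x\in Z$ is the corresponding coordinate and $k_x\neq0$.
\end{itemize}
The ordered monomials therefore span $\cL^+$, and counting dimensions shows that they form a basis. Thus $\mathrm{gr}\,\cL^+$ is a skew polynomial ring. The first two assertions follow, with the square-free monomials as a basis over $Z$.

Each $k_x$ is real, since $x^*x$ and $z_x$ are self-adjoint. Take the fibre at $z_x=k_x^{-1}\tau^{2w(x)}$ and rescale $x$ by $\tau^{-w(x)}$. As $\tau\to+\infty$, the structure constants and the involution converge to those of a twisted group algebra of $(\Z_2)^{bn^2}$ with unitary generators. For that algebra the regular trace form $\tr(a^*b)$ is positive definite. This is an open condition, and it characterizes finite-dimensional $C^*$-algebras.
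\end{proof}

By \eqref{moment} and \eqref{minors}, $K_n$ is central in $U$ and $m(K_n)^2=\det c=1$ in $\cL_h$. As $\cL_h$ is a domain, $m(K_n)=\pm1$, and evaluation in a ball gives $m(K_n)=1$. So $m$ factors through the braided Hopf algebra
$$\bU=U/(K_n-1).$$
It is a direct factor of $U/(\det z-1)$, hence locally free over $\SL(n,\C)$. It has finite global dimension, because the grading by degree identifies $\bU[\tau^{\pm1}]$ with the separable extension $U[\tau]/(\tau^n-K_n)$ of $U$.

\section{The fibres of the skein algebras}

\subsection{The trivial representation}

\begin{lemma}\label{trivial}
The map $\Phi$ induces an isomorphism $U_1\cong\fu$. The fibre of $\cL_h$ at $(1,\dots,1)$ is a matrix algebra.
\end{lemma}
\begin{proof}
The image of $\Phi$ is a subalgebra which contains $T_2$ and is stable under the adjoint action. If $f$ is a skew-primitive generator and $t\in T_2$ anticommutes with it, then $\ad(f)(t)$ is $2ft$ up to an invertible element of $\C[T_2]$. By (Q3), $\Phi$ is onto, and the dimensions agree.

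The algebra of genus one acts on the stated skein module of a solid torus, which is $U$. Its fibre at $(1,1)$ acts on $U_1$. Longitudes act by left multiplication. Meridians around the first end of the strand act by $y\mapsto\sum f(y_{(1)})y_{(2)}$, and every linear form $f$ occurs because $\Phi$ is onto. Together they give all convolutions $F'\star\id$ with $F'\in\End(U_1)$. Any $F\in\End(U_1)$ equals $(F\star S)\star\id$. By dimension, the fibre is $\End(U_1)$. For higher genus, use (S1) and the fact that the braided tensor product of $\End(E)$ and $\End(F)$ is $\End(E\otimes F)$.
\end{proof}

In particular $\bU_1=\fu/(t_n-1)$ is a direct factor of $\fu$, and $\bU$ has rank $2^{n^2-1}$.

\begin{lemma}\label{inner}
For all $c$ in a Zariski neighbourhood of $1\in\SL(n,\C)$, the following holds. For each $f\in\fu$ there is $\sum x\otimes y\in U_c\otimes U_c$, depending regularly on $c$, such that $f\cdot a=\sum m(x)\,a\,m(y)$ in every $\cL_\rho$ with $c(\rho)=c$. In particular $\cL_\rho^\fu$ is the commutant of $m(U_c)$.
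\end{lemma}
\begin{proof}
Consider the map $U_c\otimes U_c\to\fu\otimes U_c$ given by $x\otimes y\mapsto\Theta(x)(1\otimes y)$. For $c=1$ it is the bijection $x\otimes y\mapsto\Delta(x)(1\otimes y)$ of $\fu\otimes\fu$. So it is bijective near $1$. Take the preimage of $f\otimes1$ and apply \eqref{moment}.
\end{proof}

\subsection{Diagonal boundary holonomy}

\begin{proposition}\label{azumaya}
If $c(\rho)$ is diagonal, then $\cL_\rho$ is a matrix algebra. For generic $c\in T_1$, the algebra $U_c$ is semisimple.
\end{proposition}
\begin{proof}
The skein algebra is defined for variable $v$, and is flat over $\C[v^{\pm1}]$ by (S1). For $z\in Z$, the commutator with a lift of $z$, divided by $v-i$, gives a derivation $D_z$ of $\cL(Y)$. We compute it on $Z$.

Lift $z_{jk}$ to $x_{jk}^2\in\cO_v$. These lifts satisfy the matrix coproduct formula up to $v-i$ times a term killed by either counit. Such terms do not contribute to first order, because at $v=i$ a Frobenius element pairs with elements of even degree through the counit. So, to first order, the commutator of two lifts is that of matrix coefficients of a comodule with a certain $R$-matrix. This matrix consists of the coefficients, between the vectors $e_j\otimes e_j\otimes e_k\otimes e_k$, of the crossing of two pairs of strands. Multiplying the four crossings gives
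$$v^4\Bigl(\sum_{j\leq k}E_{jj}\otimes E_{kk}+q^4\sum_{j>k}E_{jj}\otimes E_{kk}+(1+q)(1-q)^2\sum_{j<k}E_{jk}\otimes E_{kj}\Bigr).$$
Modulo $(1+q)^2$ this is $1+4(1+q)r$, where
$$r=\tfrac12\,1\otimes1-\sum_{j>k}E_{jj}\otimes E_{kk}+\sum_{j<k}E_{jk}\otimes E_{kj}.$$
Note that $r+r_{21}=\sum E_{jk}\otimes E_{kj}$. Thus $D_z$ preserves $Z$, and up to a non-zero constant it is the Hamiltonian vector field of $z$ for the Fock--Rosly bracket \cite{FR} of $r$.

We now find the kernel of this Poisson structure. Using the trace form, $r$ defines maps $r_\pm$ from $\mathfrak{gl}(n,\C)$ to the two triangular subalgebras, with $r_+-r_-=\id$. A covector has a component $\zeta_j$ at each foot $j$, and $\zeta_l=-\Ad_M\zeta_j$ if a band with holonomy $M$ joins $j$ to $l$. Put $\zeta=\sum\zeta_j$ and $p_j=r_-(\zeta)+\zeta_1+\dots+\zeta_j$. The Hamiltonian vector is the infinitesimal action of $\frac12(p_{j-1}+p_j)$ at each foot $j$. It vanishes exactly when
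$$p_l=\Ad_Mp_{j-1},\qquad p_{l-1}=\Ad_Mp_j$$
for each band, that is, when the $p_j$ are parallel along $\partial Y$.

Suppose that the outer holonomy is diagonal. It then conjugates $p_0=r_-(\zeta)$ to $p_{2b}=r_+(\zeta)$, so both are diagonal and they are equal. Hence $\zeta=0$, and $p_j=0$ along the outer boundary. For $\cL_h$ this shows that the bracket is non-degenerate at $\rho$. For $U$, at a regular $c\in T$, the kernel consists of diagonal matrices, so the Hamiltonian vectors span a subspace transverse to $T$.

The discriminant of the regular trace form of $\cL(Y)$ over $Z$ is non-zero, since the generic fibre is a division algebra. Every derivation preserving $Z$ preserves the ideal it generates. So its zero set is invariant under Hamiltonian flows. It therefore contains no point where the bracket is non-degenerate. For $U$ it does not contain $T$, and since it is invariant under scaling it does not contain $T_1$. Finally, the dimension of the centre of $\cL_\rho$ is constant off this zero set, and it equals one by Lemma \ref{trivial}.
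\end{proof}

Fix a total order on weights for which positive roots are positive.

\begin{proposition}\label{annulus}
There is a dense open set $T^\circ\subset T_1$ of regular elements, stable under inversion and permutations, such that for $c\in T^\circ$:
\begin{enumerate}
\item $\bU_c$ is semisimple, and Lemma \ref{inner} applies to $c$.
\item $\bU_c$ has $2^{n-1}$ simple modules $M_\lambda$. Each is graded by weights, with a top weight space of dimension one. They are indexed by the eigenvalues $\lambda$ of $K_1,\dots,K_{n-1}$ on this line, and all choices of square roots in \eqref{minors} occur. If the top weights are normalized to be zero, all $M_\lambda$ have the same graded dimension.
\item The values of $P(s)$ on these modules are the polynomials $\prod_j(1+s\ell_j)$ with $\ell_j^2=\eta c_{jj}$, for all choices of the $\ell_j$ with a certain fixed product.
\end{enumerate}
\end{proposition}
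\begin{proof}
Part (1) has been proved. For the rest, it is enough to work over an algebraic closure of the function field $\C(T_1)$. The torus $T$ acts on each matrix block by inner automorphisms, so the simple modules are graded.

The weight zero part of $\bU_c$ is spanned by monomials in the $K_k$ and by products $xy$ with $y$ of positive weight. This holds at $c=1$ by (Q3), and it is an open condition. The products $xy$ kill top weight vectors, and the $K_k$ commute by \eqref{moment}. So the top weight space of a simple module is a line. As the central idempotents have weight zero, the character $\lambda$ determines the module.

The $K_k^2$, for $k<n$, are independent coordinates on $T_1$. So the Galois group permutes the $2^{n-1}$ possible characters transitively, and it preserves the grading. This proves (2). The coefficients of $P$ are central by \eqref{moment}, satisfy \eqref{square}, and the last one is constant on $\bU$. The Galois group is also transitive on the solutions of these conditions, which proves (3).
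\end{proof}

Let $\Omega\subset G^{2h}$ be the Zariski open set where $\cL_\rho$ is a matrix algebra, $\bU_{c(\rho)}$ is semisimple, and Lemma \ref{inner} applies. It contains $c^{-1}(T^\circ)$.

\begin{notation}
Whenever $\cL_\rho$ is a matrix algebra, $\cV_\rho$ is its simple module, of dimension $2^{hn^2}$. For $\rho\in\Omega$, let $\cC_\rho=\cL_\rho^\fu$, the commutant of $m(\bU_{c(\rho)})$.
\end{notation}

\begin{proposition}\label{commutant}\mbox{}
\begin{enumerate}
\item Conjugate points of $\Omega$ have isomorphic algebras $\cC_\rho$, by an isomorphism which fixes $m(P)$. For real points conjugate under $\GL(n,\R)$, it is a $*$-isomorphism.
\item If $c(\rho)\in T^\circ$, then $\cV_\rho=\bigoplus_\lambda M_\lambda\otimes N_\lambda$, where the $N_\lambda$ are the simple $\cC_\rho$-modules and all have the same dimension. In particular $\cL_\rho$ is free over $\bU_{c(\rho)}$.
\end{enumerate}
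\end{proposition}
\begin{proof}
The coaction on $\cL_h^\fu$ takes values in $Z_0$. So $G$ acts on $\cL_h^\fu$, covering conjugation on $G^{2h}$, and real elements commute with $*$. Over $\Omega$, the algebra $\cL_h^\fu$ is the commutant of a separable algebra, so its formation commutes with taking fibres. This proves (1).

The simple $\bU_{c(\rho)}$-modules form a finite unramified covering of $\Omega$, on which the multiplicity in $\cV_\rho$ is locally constant. Take $A_1$ diagonal, $B_1$ a cyclic permutation matrix, and the other matrices equal to $1$. The homomorphism $A_1\mapsto[A_1,B_1]$ from $T$ onto $T_1$ has connected kernel, so it has a section. Along this section the monodromy of the covering is transitive, by the proof of Proposition \ref{annulus}. So all multiplicities are equal.
\end{proof}

\section{The signature of a representation}

Now let $h=g$ and $\cL=\cL_g$, and put $I=m(\ker\varepsilon)$. The algebra $\cA(X)$ of the introduction is the quantum Hamiltonian reduction
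$$\cA(X)=(\cL/\cL I)^{\mathrm{inv}},$$
where invariants are taken for the coaction of $\cO$. It depends only on the closed oriented surface \cite{BBJ2}. The algebra $Z^G$ maps to its centre, and $\cA_\rho$ is the quotient by the maximal ideal of $Z^G$ defined by $\rho$.

Let $c(\rho)=1$. By Proposition \ref{azumaya}, $\cL_\rho=\End(\cV_\rho)$, and $\fu\cong U_1$ acts on $\cV_\rho$ through $m$. Put
$$W_\rho=\{x\in\cV_\rho\mid Ix=0\}.$$

\begin{proposition}\label{projective}
If $\rho$ is a smooth point of $\Hom(\pi_1X,G)$, then $\cV_\rho$ is a projective $\fu$-module, the integral $\Lambda$ induces an isomorphism $\cV_\rho/I\cV_\rho\cong W_\rho$, and $\dim W_\rho$ does not depend on $\rho$.
\end{proposition}
\begin{proof}
Since $c$ is a submersion at $\rho$, it has a formal section through $\rho$. The restriction of $\cL$ to this section is a $\bU$-module which is flat over $\C[\SL(n,\C)]$. It has a finite projective resolution over $\bU$. By flatness the resolution remains exact over $1\in\SL(n,\C)$. So $\cL_\rho$ has finite projective dimension over $\bU_1$. This algebra is self-injective, being a direct factor of $\fu$, so $\cL_\rho$ and $\cV_\rho$ are projective.

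The second assertion holds for free modules by Lemma \ref{unimodular}, hence for projective ones. It shows that $\dim W_\rho$ is both upper and lower semicontinuous on the smooth locus, which is connected.
\end{proof}

Let $\rho$ be real and smooth. The involution of $\End(\cV_\rho)$ is the adjoint for a non-degenerate Hermitian form $\langle\ ,\ \rangle$, unique up to a real factor. By Lemma \ref{unimodular} we may normalize $\Lambda$ so that $\Lambda^*=\Lambda$.

\begin{definition}
Give $W_\rho$ the non-degenerate Hermitian form
$$(\Lambda x,\Lambda y)=\langle x,\Lambda y\rangle.$$
The \emph{signature} $\sigma(\rho)$ is the absolute value of its signature.
\end{definition}

Locally the form can be chosen continuously in $\rho$, and its rank is constant. So $\sigma$ is locally constant on the real smooth points. Elements of $\cL_\rho^\fu$ act on $W_\rho$, and $*$ is their adjoint for this form.

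\begin{proposition}\label{fibre}
If $\rho$ is irreducible, then $\cA_\rho\cong\End(W_\rho)$ and $\cL^{\mathrm{inv}}\to\cA_\rho$ is onto. If $\rho$ is also real, $*$ descends to the adjoint on $\End(W_\rho)$, and $\sigma(\rho)$ depends only on the conjugacy class of $\rho$.
\end{proposition}
\begin{proof}
Over the smooth locus, $\cL/\cL I$ is a vector bundle with fibres $\cV_\rho\otimes W_\rho^*$. By \eqref{moment}, $\fu$ acts through the first factor, which is projective. So the $\fu$-invariants are the image of $\Lambda$. They form a $G$-equivariant vector bundle with fibres $W_\rho\otimes W_\rho^*$, onto which $\cL^\fu$ surjects. The orbit of an irreducible $\rho$ is closed, and its stabilizer is the centre, which acts trivially. By Luna's slice theorem, taking $G$-invariants preserves this fibre and this surjection. The last assertions follow.
\end{proof}

\begin{remark}\label{natural}
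Every mapping class of $X$ is represented by a diffeomorphism of the complement of a disc, fixing its boundary. This acts on $\cL$ and commutes with $*$ and $m$. It acts on $Z$ in the usual way, up to a character $\pi_1X\to\{\pm1\}$ coming from the framings of Frobenius strands. For odd $n$ this character is trivial, by (Q1).
\end{remark}

\begin{lemma}\label{negative}
Let $\rho$ be real and smooth. If some $\eta A_j$ or $\eta B_j$ has a simple negative eigenvalue, then $\sigma(\rho)=0$.
\end{lemma}
\begin{proof}
Let $M$ be this matrix $A_j$ or $B_j$. There is a real $\tau$ with $\det(1+\tau^2\eta M)<0$. Let $a$ be the image of $P(i\tau)$ under the map given by the band of $M$. It is invariant, so it acts on $W_\rho$. By \eqref{square}, $a^*a=\det(1+\tau^2\eta M)$. So the form on $W_\rho$ is isomorphic to its negative.
\end{proof}

\begin{proposition}\label{vanishing}
The signature extends to a locally constant function on $\cR_{\GL(n,\R)}$, which vanishes outside $\cH^+$.
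\end{proposition}
\begin{proof}
By Proposition \ref{local}, $\sigma$ takes a single value on the smooth points near any reductive representation. This defines the extension. It is invariant under conjugation, because irreducible points are dense among the smooth ones. By Lemmas \ref{diagonal} and \ref{negative}, it vanishes on each non-Hitchin component. Lemma \ref{negative} applies directly to the Hitchin components other than $\cH^+$.
\end{proof}

\section{Cutting along a separating curve}

Let $g=h'+h''$ and $\rho=(\rho',\rho'')$. In this section we assume that $\rho'$ is irreducible and that
$$c=c(\rho'')=c(\rho')^{-1}\in T^\circ .$$
Such points exist by the proof of Proposition \ref{commutant}, and they are smooth. The algebra $\cL_\rho$ is the braided tensor product of $\cL_{\rho'}$ and $\cL_{\rho''}$. The subalgebras $\cC_{\rho'}$ and $\cC_{\rho''}$ consist of invariants, so they commute with each other and act on $W_\rho$. Let $e_\lambda\in\cC_{\rho''}$ be the image under $m''$ of the central idempotent of $M_\lambda$.

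\begin{proposition}\label{cut}
We have $\dim W_\rho=2^d$. Each $e_\lambda W_\rho$ is a simple $\cC_{\rho'}\otimes\cC_{\rho''}$-module of dimension $2^{d-n+1}$. In particular $\cC_{\rho''}$ acts faithfully on $W_\rho$.
\end{proposition}
\begin{proof}
Let $\cB$ be the braided tensor product of $\cL_{h'}$ and $\bU$. By (S2), $m$ factors through $\cB$. The map
$$\cL_{h'}\otimes\bU\longrightarrow\cB,\qquad a\otimes x\longmapsto a\,m(x)=\sum a\,m'(x_{(1)})\otimes x_{(2)}$$
is bijective, with inverse given by the antipode. Hence $\cB/\cB I\cong\cL_{h'}$, and $1\otimes x$ corresponds to $m'(Sx)$.

Pass to the fibre $\cB_\rho$ at $(\rho',c)$. By Proposition \ref{commutant}, $\cL_\rho$ is a free right $\cB_\rho$-module of rank $\dim\cL_{\rho''}/\dim\bU_c$. So
$$\dim\cV_\rho\cdot\dim W_\rho=\dim\cL_\rho/\cL_\rho I=2^{2gn^2-(n^2-1)},$$
which gives $\dim W_\rho=2^d$. Freeness also gives $\cB_\rho\cap\cL_\rho I=\cB_\rho I$. Since $m'S$ is injective on $\bU_c$, it follows that $e_\lambda$ is not in $\cL_\rho I$, the annihilator of $W_\rho$. So $e_\lambda W_\rho\neq0$.

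Each $M_\lambda$ has dimension $2^{n(n-1)/2}$. By Proposition \ref{commutant}, every simple $\cC_{\rho'}\otimes\cC_{\rho''}$-module therefore has dimension
$$2^{gn^2-2(n-1)-n(n-1)}=2^{d-n+1}.$$
As there are $2^{n-1}$ non-zero summands $e_\lambda W_\rho$, each is simple.
\end{proof}

Recall the representations $\rho_t$ from \eqref{twist}.

\begin{proposition}\label{parseval}
Suppose that $\rho$ is real and that $\cC_{\rho'}$ and $\cC_{\rho''}$ are $C^*$-algebras. Then
$$\sum_{t\in T_2/\pm1}\sigma(\rho_t)^2=2^{2d}.$$
\end{proposition}
\begin{proof}
The $e_\lambda$ are central idempotents of a $C^*$-algebra, so they are self-adjoint, and the summands $e_\lambda W_\rho$ are orthogonal. Each is a simple module over a $C^*$-algebra, so the form on it is definite, with some sign $\epsilon_\lambda$. We determine how these signs change with $t$.

Regard $\bU_c$ as a subalgebra of $\cL_{\rho''}$. For $s\in T$, the action on weights gives an isomorphism $\alpha_s$ from $\cL_{\rho''}$ to the fibre at the conjugate of $\rho''$ by $s^2$. Let $\hat s\in\bU_c$ act on each $M_\lambda$ through its grading, with top weight zero. Then $\alpha_s=\Ad(\hat s)$ on $\bU_c$. So the isomorphisms
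$$\gamma_s=\alpha_s\circ\Ad(\hat s)^{-1}$$
are the identity on $\bU_c$, and they satisfy $\gamma_s\gamma_{s'}=\gamma_{ss'}$. By Lemma \ref{inner} they are $\fu$-equivariant. Hence $\id\otimes\gamma_s$ is an isomorphism of braided tensor products which commutes with $m$.

Since $*$ preserves weights, ${*}\circ\alpha_s=\alpha_{\bar s}\circ{*}$. So, on the block of $M_\lambda$, the element $\hat s^*$ is the product of $\hat{\bar s}^{-1}$ and a character of $\bar s$. Comparing eigenvalues, this character is the lowest weight of $M_\lambda$, which does not depend on $\lambda$ by Proposition \ref{annulus}. Therefore ${*}\circ\gamma_s=\gamma_{\bar s}\circ{*}$.

Given $t\in T_2$, choose $s$ with $s^2=t$, so that $\bar s=s^{-1}$. Identify $\cL_{\rho_t}$ with $\cL_\rho$ by $\id\otimes\gamma_s$. The involution of the second factor becomes $\gamma_s^{-1}\circ{*}\circ\gamma_s=\gamma_t\circ{*}$. Write $t$ as a product of some $t_k$, and let $K_t$ be the product of the corresponding $K_k$. By \eqref{moment} and \eqref{minors}, $\alpha_t=\Ad(K_t)$ on $\cL_{\rho''}$. So $\gamma_t=\Ad(K_t\hat t^{-1})$, where $K_t\hat t^{-1}$ is central in $\bU_c$. Evaluating on top weight vectors, this element is a scalar multiple of
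$$y_t=\sum_\lambda\frac{\lambda(K_t)}{\lambda_0(K_t)}\,e_\lambda,$$
for any fixed $\lambda_0$. The coefficients are $\pm1$, and $y_t$ commutes with $\cL_{\rho'}$ and with $m(U)$.

It follows that the Hermitian form of $\rho_t$ is $(x,y_tx')$ on $W_\rho$, up to a real factor. Hence
$$\sigma(\rho_t)=2^{d-n+1}\Bigl|\sum_\lambda\epsilon_\lambda\frac{\lambda(K_t)}{\lambda_0(K_t)}\Bigr|.$$
By Proposition \ref{annulus}, the functions $t\mapsto\lambda(K_t)/\lambda_0(K_t)$ are all the characters of $T_2/\pm1$. The result is Parseval's identity for this group of order $2^{n-1}$.
\end{proof}

\section{Connected components of spaces of representations}

\begin{lemma}\label{real}
Let $\rho\in\Omega$ be real, with $c(\rho)$ conjugate in $G$ to an element of $T^\circ$. If $\cC_\rho$ is a $C^*$-algebra, the eigenvalues of $c(\rho)$ are real.
\end{lemma}
\begin{proof}
The coefficients of $m(P)$ are self-adjoint elements of $\cC_\rho$. By Propositions \ref{annulus} and \ref{commutant}, all the polynomials $\prod(1+s\ell_j)$ listed there are therefore real. Suppose that $\ell_1$ is not real, say $\bar\ell_1=\ell_2$. Since $n\geq3$, we may change the signs of $\ell_1$ and $\ell_3$. The new list contains $\ell_2$, but not $\bar\ell_2=\ell_1$, because the $\ell_j^2$ are distinct. This is a contradiction.
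\end{proof}

\begin{theorem}\label{main}
Let $n\geq3$ and $g\geq2$. Then $\sigma=2^d$ on $\cH^+$, and $\sigma=0$ on every other component of $\cR_{\GL(n,\R)}$.
\end{theorem}
\begin{proof}
The second statement is Proposition \ref{vanishing}. For the first, it is enough to find one $\rho$ to which Proposition \ref{parseval} applies. Indeed, $\sigma(\rho_t)=0$ unless $\rho_t\in\cH^+$, and by Lemma \ref{onetwist} this happens for at most one $t$. So some $\rho_t$ lies in $\cH^+$ and has $\sigma(\rho_t)=2^d$.

Suppose first that $g=2h$. By Proposition \ref{degeneration}, the real $\rho'\in G^{2h}$ for which $\cL_{\rho'}$ is a $C^*$-algebra are Zariski dense. Choose one such that $\rho'$ and $\rho''=(\rho')^\kappa$ are irreducible, lie in $\Omega$, and have boundary holonomy conjugate into $T^\circ$. By Lemma \ref{reverse}, both $\cC_{\rho'}$ and $\cC_{\rho''}$ are $*$-subalgebras of $C^*$-algebras. By Lemma \ref{real}, we can conjugate $\rho'$ and $\rho''$ separately by real matrices so that $c(\rho'')=c(\rho')^{-1}\in T^\circ$. By Proposition \ref{commutant}, this does not change the two $C^*$-algebras. The theorem is thus proved in even genus.

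Together with the faithfulness in Proposition \ref{cut}, this has the following consequence for every $h\geq1$:
\begin{quote}
If $\theta\in\GL(n,\R)^{2h}$ has $c(\theta)\in T^\circ$ and is the second half of a representation in $\cH^+$ of genus $2h$, then $\cC_\theta$ is a $C^*$-algebra.
\end{quote}

Now let $g=h'+h''$ be arbitrary. Take a point $\rho_0\in\cH^+$ coming from a hyperbolic metric on $X$, and cut along the separating geodesic. Doubling the two pieces shows that each of $\rho_0'$ and $\rho_0''$ is the second half of a representation in $\cH^+$, of genus $2h'$ or $2h''$. The first halves of these doubles are irreducible, so $c$ is a submersion there. Hence all real points close to $\rho_0'$ or $\rho_0''$ have such extensions too. For the same reason, there is $\rho$ close to $\rho_0$ with $c(\rho'')$ conjugate over $\R$ into $T^\circ$. After this conjugation, both $\cC_{\rho'}$ and $\cC_{\rho''}$ are $C^*$-algebras.
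\end{proof}

With Propositions \ref{projective}, \ref{fibre} and \ref{cut}, this proves Theorem \ref{main1}.

\begin{proof}[Proof of Theorem \ref{main2}]
If the form on $W_\rho$ is definite, $W_\rho$ is a Hilbert space on which $\cA_\rho$ acts. Otherwise there is $a\neq0$ in the simple algebra $\cA_\rho$ with $a^*a=0$, so every $*$-representation on a Hilbert space is zero. Finally, $\rho$ is Hitchin if and only if $\chi\rho\in\cH^+$ for some $\chi$, which is then unique.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
A Hitchin representation has exactly one lift with determinant $\pm1$ in $\cH^+$, and any other representation has none. So $\sigma$ is $2^d$ on the Hitchin component and $0$ elsewhere. The remaining components are distinguished by topological type, by \cite[Theorem 10.2]{Ol} for even $n$ and by \cite{Hi} for odd $n$.
\end{proof}

\end{document}
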